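\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\swapnumbers
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\def\E{{\rm E}}\def\F{{\rm F}}
\def\C{\mathbb C}\def\R{\mathbb R}\def\N{\mathbb N}\def\Z{\mathbb Z}
\def\fa{\mathfrak a}\def\ff{\mathfrak f}\def\fg{\mathfrak g}\def\fh{\mathfrak h}
\def\cL{\mathcal L}\def\cO{\mathcal O}\def\cQ{\mathcal Q}\def\cR{\mathcal R}
\def\cS{\mathcal S}\def\cX{\mathcal X}\def\cB{\mathcal B}\def\bt{\mathbf t}
\def\al{\alpha}\def\de{\delta}\def\De{\Delta}\def\la{\lambda}\def\La{\Lambda}
\def\om{\omega}\def\Om{\Omega}\def\ep{\varepsilon}
\def\vol{\operatorname{vol}}\def\tr{\operatorname{tr}}\def\re{\operatorname{Re}}

\begin{document}
\title{A local relative trace formula in arbitrary rank}
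\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the spectral side of the local relative trace formula for every tempered $p$-adic symmetric pair $(G,H)$. This includes all Galois pairs, with no condition on the group, the quadratic extension or the residual characteristic. The spectral side is a closed formula in the regularized periods of constant terms of normalized Eisenstein integrals. It extends the result of P.~Delorme and P.~Harinck for $PGL(2)$. For non tempered pairs the truncated kernel can grow exponentially, so that the range is optimal. With the geometric side of Delorme, Harinck and Souaifi, we obtain a local relative trace formula for all split groups and unramified extensions. We also invert elliptic orbital integrals.
\end{abstract}

\section{Introduction}

Let $\F$ be a non archimedean local field of characteristic $0$, let $G$ be a connected reductive group over $\F$ and let $H$ be a symmetric subgroup of $G$. The main examples are the Galois pairs $G=\underline H(\E)$, $H=\underline H(\F)$, where $\E/\F$ is a quadratic extension. We compute the spectral side of the local relative trace formula of $(G,H)$, in any rank and for arbitrary test functions.

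For $f=f_1\otimes f_2$ with $f_1,f_2\in C_c^\infty(G)$, set
$$K_f(x,y)=\int_G f_1(x^{-1}gy)f_2(g)\,dg,\qquad K^T(f)=\int_{H\times H}K_f(x,y)u(x,T)u(y,T)\,dx\,dy,$$
where $u(\cdot,T)$ cuts out a compact subset of $H$ which grows with a parameter $T$ in a Weyl chamber. On the model of Arthur's local trace formula \cite{Ar}, one looks for a geometric and a spectral asymptotic expansion of the truncated kernel $K^T(f)$.

Delorme, Harinck and Souaifi \cite{DHSo} found the geometric expansion for Galois pairs with $\underline H$ split, $\E/\F$ unramified and odd residual characteristic. They asked for a spectral expansion in terms of the regularized periods which Feigon \cite{F} had introduced for $PGL(2)$, in analogy with \cite{JLR}. Delorme and Harinck \cite{DH} obtained it for $\underline H=PGL(2)$. Another rank one formula is studied in \cite{Sp}. In higher rank, Beuzart-Plessis \cite{BP} proved a simple trace formula for Galois pairs under a cuspidality assumption, and Li \cite{Li} treated the tangent spaces of the Guo--Jacquet pairs. To our knowledge, the question of \cite{DHSo} has remained open in higher rank.

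We call $(G,H)$ tempered if it satisfies the root inequality (\ref{temp}) below. By the Plancherel formula, $K^T(f)$ is an integral over the tempered dual of $G$ of products of two truncated periods. Each of them is a sum of oscillating terms with poles on the unitary axis. In rank one, it suffices to take residues at one point. In higher rank, the polar divisors of the two factors overlap, and they do not cross normally.

We attach a complex of cubes to each series $i_P^G\tau_\la$ of tempered representations, and a linear form $P^T_\ff(\la)$ to each face $\ff$ of this complex. Up to an elementary factor, it is a finite sum of regularized periods over Levi subgroups of $H$ (cf. (\ref{factor})). We shift the spectral parameter of one of the two factors by a small $\La$. We then reduce the integral to sums over the lattice points of polytopes, which we compute exactly.

Our main result (cf. Theorem \ref{SS}) states that, for every tempered pair, $K^T(f)$ is equal, up to an exponentially small error, to the quasi-polynomial
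$$k^T(f)=\sum_{(M,\tau)}c(\tau)\lim_{\La\to0}\sum_{\ff,\ff'}\int\sum_\psi P^T_{\ff}\big(\la+\La,\Pi_{\la+\La}(f)\psi\big)\,\overline{P^T_{\ff'}(-\bar\la,\psi)}\,d\la .$$
Here $c(\tau)$ is a Plancherel constant and the sum over $\psi$ is a generalized matrix coefficient. The faces $\ff$ and $\ff'$ meet at a vertex and satisfy an explicit positivity condition, and $\la$ runs over a translate of a compact group determined by them. For $PGL(2)$, the limit gives the terms of \cite{DH}. For a non tempered pair, $K^T(f)$ grows exponentially for some $f$, so that no expansion of this form exists (cf. Proposition \ref{nontemp}).

The limit in $\La$ is modelled on Arthur's $(G,M)$-families. Our combinatorial tools are Brion's theorem and a variant with characters of Paradan's decomposition of partition functions (cf. \cite{SV}). The positivity condition is akin to the displacement rule of Fulton and Sturmfels \cite{FS}.

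Comparison with \cite{DHSo} gives a local relative trace formula for every split group (Theorem \ref{LRTF}). As we quote the geometric expansion, this identity keeps the hypotheses of \cite{DHSo}. The inversion of elliptic orbital integrals (Corollary \ref{inv}) holds for all tempered pairs.

\section{Notation}\label{not}

Let $q$ be the cardinality of the residue field of $\F$ and let $\pi_\F$ be a uniformizer. We use the same letter for an $\F$-group and for its group of $\F$-points. If $Z$ is a cocharacter of a split torus, we set $a_Z=Z(\pi_\F)$. If $M$ is reductive with split center $A_M$, we set $\fa_M=X_*(A_M)\otimes\R$, and we define $h_M:M\to\fa_M$ by $q^{-\langle\chi,h_M(m)\rangle}=|\chi(m)|_\F$ for the rational characters $\chi$ of $M$.

Let $H$ be the identity component of the fixed group of an involution of $G$. We fix a maximal split torus $A_0$ of $H$, with centralizer $M_0$ in $H$, a minimal parabolic subgroup $P_0\supset M_0$ of $H$, and a special maximal compact subgroup $K_H$ of $H$ in good position relative to $A_0$. We write $\fa_0=\fa_{M_0}$ and $h=h_{M_0}$.

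Let $A$ be the largest subtorus of $A_0$ which is central in $G$. In general, one defines $K^T(f)$ by an integral over $\mathrm{diag}(A)\backslash(H\times H)$, as in \cite{DHSo}. This is the truncated kernel of $(G/A,H/A)$ for the functions $\int_Af_i(a\,\cdot)\,da$. Hence we assume that $A$ is trivial. We also leave aside the case where $H$ is compact, in which no truncation occurs.

Let $A_1\supset A_0$ be a maximal split torus of $G$, with Weyl group $W^G$. We fix a rational $W^G$-invariant scalar product on $X_*(A_1)\otimes\R$. We extend it bilinearly, and we use it to identify subspaces with their duals. The nonzero weights of $A_0$ in the Lie algebra $\fg$ of $G$ form a root system, with Weyl group $W=N_G(A_0)/Z_G(A_0)$ (cf. \cite{HW}, \S3 and \cite{GO}, \S3). Let $\De$ be a basis for which the roots of $P_0$ are positive, and let $\varpi_\al$, $\al\in\De$, be the fundamental weights. The dominant cone of $\fa_0$ is contained in a closed chamber of $W^G$.

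Let $I\subset\De$. We denote by $W_I$ the subgroup of $W$ generated by the reflections of $I$, by $\fa_I$ the common kernel of the $\al\in I$, and by $X_I$ the orthogonal projection of $X\in\fa_0$ on $\fa_I$. We set $\cL_I=X_*(A_0)\cap\fa_I$. We say that $X$ is $I$-dominant if $\al(X)\geq0$ for $\al\in I$. For $I,J\subset\De$ and $T\in\fa_0$, we set
$$D_{I,J}(T)=\{X\in\fa_0;\ \al(X)\geq0\text{ for }\al\in I,\ \varpi_\al(X-T)\leq0\text{ for }\al\notin J\},\qquad D(T)=D_{\De,\emptyset}(T).$$
We fix vectors $e^J_\al\in X_*(A_0)$, $\al\in\De$, which are positive multiples of the basis dual to $(\al)_{\al\in J}\cup(-\varpi_\al)_{\al\notin J}$. Thus $D_{J,J}(T)=T_J+\sum_\al\R_{\geq0}\,e^J_\al$. Since $\al(\beta^\vee)\leq0$ for distinct simple roots, we have, for dominant $T$,
\begin{gather}
\al(T_J)\geq\al(T)\quad(\al\notin J),\qquad \varpi_\al(T-T_J)\geq\al(T)/2\quad(\al\in J),\label{slack}\\
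X\in D(T)\text{ and }\varpi_\al(X-T)=0\ \Longrightarrow\ \al(X)\geq\al(T).\label{opp}
\end{gather}

Let $\cX$ be the lattice generated by $Wh(M_0)$. For $\de>0$, let $\cX_\de$ be the set of nonzero $T\in\cX$ such that $\al(T)\geq\de\|T\|$ for all $\al\in\De$. A quasi-polynomial is a function on $\cX$ which is polynomial on each coset of a sublattice of finite index.

Let $Q_I$ be the parabolic subgroup of $G$ whose Lie algebra is the sum of the weight spaces of $A_0$ which are nonnegative on the dominant elements of $\fa_I$. Let $\cQ_I$ be the set of $W$-conjugates of $Q_I$ which contain $P_0$. Let $Q=wQ_Iw^{-1}=LU$ be in $\cQ_I$, with $L\supset Z_G(A_0)$. We set $L_H=L\cap H$ and $K_L=K_H\cap L$. For $l\in K_LmK_L$ with $m\in M_0$, let $X_Q(l)\in\cX$ be the $I$-dominant point of $W_Iw^{-1}h(m)$. The truncation function $u(\cdot,T)$ is the characteristic function of $\{x\in H;\ X_G(x)\in D(T)\}$.

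We fix Haar measures on $G$ and $H$. By Macdonald's formula for the volume of a double coset (\cite{M}, \S3.2; cf. \cite{Ar}, \S1), we can normalize the measures on the groups $L_H$ so that the following holds. If $Q'=L'U'\subset Q$, if $h(m)$ is dominant for $P_0\cap L$, and if the roots of $U'\cap L$ are positive on $h(m)$, then
\begin{equation}\label{mac}
\vol(K_LmK_L)=\de_{Q'\cap L_H}(m)^{-1}\vol(K_{L'}mK_{L'}).
\end{equation}

For $X\in\fa_0$, let $\rho_\fg(X)=\frac12\sum_\beta|\beta(X)|$, where $\beta$ runs over the weights of $A_0$ in $\fg$, with multiplicities. We define $\rho_\fh$ in the same way. We say that $(G,H)$ is \emph{tempered} if
\begin{equation}\label{temp}
2\rho_\fh\leq\rho_\fg\quad\text{on }\fa_0.
\end{equation}
For real groups, this is the criterion of Benoist and Kobayashi \cite{BK} for $L^2(G/H)$ to be tempered. For $Q=wQ_Iw^{-1}\in\cQ_I$, let $\kappa_Q$ be the character $\de_Q^{1/2}\de_{Q\cap H}^{-1}$ of $L_H$. Then (\ref{temp}) means that $\kappa_Q(a_{wZ})\leq1$ for all such $Q$ and all dominant $Z\in\cL_I$. We say that $Q$ is \emph{critical} if $\kappa_Q(a_{wZ})=1$ for all $Z\in\cL_I$. If $Q'\subset Q$ and $Q'$ is critical, so is $Q$.

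For a Galois pair, $\fg\simeq\fh\oplus\fh$ as an $H$-module. Hence (\ref{temp}) is an equality, $\cQ_I=\{Q_I\}$, $\kappa_Q=1$, and $u(\cdot,T)$ is the truncation function of \cite{Ar}, \cite{DHSo} and \cite{DH}. Other tempered pairs are $(GL_n,SO_n)$, $(GL_{2n}(\F),GL_n(\E))$, and $(GL_{m+n},GL_m\times GL_n)$ with $|m-n|\leq1$.

\section{Normalized Eisenstein integrals and their constant terms}

We fix representatives $(M,\tau)$, modulo conjugation and unitary unramified twists, of the pairs formed by a Levi subgroup $M\supset A_1$ of $G$ and a discrete series representation $\tau$ of $M$. For each of them, we fix a parabolic subgroup $P$ with Levi subgroup $M$. We set $\Gamma=h_M(M)$ and $\tau_\la=\tau\otimes e^{\langle\la,h_M(\cdot)\rangle}$. We view $\la$ in the quotient $\cO_\C=\mathrm{Hom}(\Gamma,\C^*)$ of $\fa_{M,\C}$, and we denote by $\cO$ the compact torus $\re\la=0$. On a coset of a closed subgroup of $\cO$, the symbol $d\la$ always denotes the invariant probability measure.

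Let $\pi_\la=i_P^G\tau_\la$. Let $A(P',P,\tau_\la)$ be the standard intertwining operators, and let $j(\tau_\la)$ be the scalar $A(P,\bar P,\tau_\la)A(\bar P,P,\tau_\la)$. The Plancherel formula (\cite{W}, Th\'eor\`eme VIII.1.1) gives explicit constants $c(\tau)>0$ such that
\begin{equation}\label{planch}
\varphi(1)=\sum_{(M,\tau)}c(\tau)\int_\cO j(\tau_\la)^{-1}\tr\pi_\la(\varphi)\,d\la,\qquad\varphi\in C_c^\infty(G).
\end{equation}
Only finitely many of the series $\pi_\la$ have nonzero vectors fixed by a given open subgroup.

Let $(\Pi_\la,V)$ be the compact realization of the representation $i_P^G\tau_\la\otimes i_{\bar P}^G\check\tau_{-\la}$ of $G\times G$. The space $V$ and its scalar product do not depend on $\la$. As in \cite{DH}, the normalized Eisenstein integral is defined by
$$E^0(\la,v\otimes\check v)(g)=\langle\pi_\la(g)v,\ A(\bar P,P,\check\tau_{-\la})^{-1}\check v\rangle .$$

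Let $\cR$ be the set of parabolic subgroups $R\supset M$ of the form $sQ_Is^{-1}$, with $s\in W^G$ and $I\subset\De$. The set $I=I_R$, called the type of $R$, and the isometry $\iota_R=s|_{\fa_I}:\fa_I\to\fa_M$ depend only on $R$, and they determine $R$. For $J\supset I_R$, there is a unique $S\in\cR$ of type $J$ which contains $R$, and $\iota_S$ is the restriction of $\iota_R$. If $\om_\tau$ is the central character of $\tau$, we define a character of $\cL_I$ by
$$\om_{R,\la}(Z)=\om_\tau(a_{\iota_RZ})\,e^{\langle\la,\iota_RZ\rangle}.$$

\begin{lem}\label{ct}
Let $Q=wQ_Iw^{-1}=LU\in\cQ_I$ and $\psi\in V$. For generic $\la\in\cO$, the weak constant term of $E^0(\la,\psi)$ along $Q$ is a sum of functions $E^0_{R,Q}(\la,\psi)$ on $L$, indexed by the $R\in\cR$ of type $I$, with the following properties.
\begin{enumerate}
\item Write $R=L_RU_R=sQs^{-1}$. Then $E^0_{R,Q}(\la,\psi)$ is a finite linear combination of matrix coefficients of the family $s^{-1}(i^{L_R}_{P\cap L_R}\tau_\la)$, with vectors independent of $\la$ and scalars holomorphic in a neighborhood of $\cO$. For $Z\in\cL_I$, translation by $a_{wZ}$ multiplies it by $\om_{R,\la}(Z)$.
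\item If $Q'\in\cQ_{I'}$ is contained in $Q$, the weak constant term of $E^0_{R,Q}(\la,\psi)$ along $Q'\cap L$ is the sum of the $E^0_{R',Q'}(\la,\psi)$ over the $R'\subset R$ of type $I'$.
\end{enumerate}
In particular, $E^0=E^0_{G,G}$ is holomorphic in a neighborhood of $\cO$.
\end{lem}

\begin{proof}
Set $P_1=(P\cap L_R)U_R$, $P_2=(P\cap L_R)\bar U_R$ and
$$C_R(\la)=A(P_1,P,\tau_\la)\otimes A(P_2,P,\check\tau_{-\la})A(\bar P,P,\check\tau_{-\la})^{-1}.$$
By (\cite{W}, Proposition V.1.1), the weak constant term is a sum over $R$. Up to a constant, the term of index $R$ is the matrix coefficient attached to the value of $C_R(\la)\psi$ at $(s,s)$.

Write the intertwining operators as products of rank one operators, attached to reduced roots $\beta$ of $A_M$ in $P$. On $\cO$, the operator attached to $\beta$ is a unitary operator multiplied by $j_\beta(\tau_\la)^{1/2}$, and $j_\beta^{-1}$ is regular on $\cO$ (\cite{W}, IV.3 and V.2). A root outside $L_R$ separates $P$ from exactly one of $P_1$ and $P_2$, and a root in $L_R$ from neither. Hence the norm of $C_R(\la)$ is a constant multiple of $\prod_\beta j_\beta(\tau_\la)^{-1/2}$, where $\beta$ runs over the reduced roots in $P\cap L_R$. It is therefore bounded on $\cO$. The poles of $C_R$ lie on divisors on which some $\langle\la,\beta^\vee\rangle$ is constant. If such a divisor meets $\cO$, the intersection is Zariski dense in the divisor. Thus $C_R$ has no pole on $\cO$, which proves {\it 1}.

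The characters $\om_{R,\la}$, for $R$ of type $I$, are distinct for generic $\la$. Hence {\it 2} follows from the transitivity of weak constant terms (\cite{W}, III.5).
\end{proof}

\section{The truncated kernel}

We fix $f=f_1\otimes f_2$ and a small compact open subgroup $K'$ of $G$ under which $f_1$ and $f_2$ are biinvariant. Let $\cB$ be an orthonormal basis of the finite dimensional space $V^{K'\times K'}$. The truncated period is
$$P^T(\la,\psi)=\int_HE^0(\la,\psi)(x)\,u(x,T)\,dx.$$
For $\La$ near $0$ in $\fa_{M,\C}$, we define a holomorphic function by
\begin{equation}\label{Ktau}
K^T_\tau(\La)=\sum_{\psi\in\cB}\int_\cO P^T\big(\la+\La,\Pi_{\la+\La}(f)\psi\big)\,\overline{P^T(-\bar\la,\psi)}\,d\la .
\end{equation}

\begin{lem}\label{kernel}
We have $K^T(f)=\sum_{(M,\tau)}c(\tau)K^T_\tau(0)$, and the sum is finite.
\end{lem}

\begin{proof}
Let $\check f_2(g)=f_2(g^{-1})$. By (\ref{planch}), $K_f(x,y)$ is the Plancherel integral of
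$$\tr\big(\pi_\la(x)\pi_\la(f_1)\pi_\la(y)^{-1}\pi_\la(\check f_2)\big)=\sum_b\tr\big(\pi_\la(x)\pi_\la(f_1)\,b\,\pi_\la(\check f_2)\big)\,\overline{\tr(\pi_\la(y)b)},$$
where $b$ runs over a Hilbert--Schmidt orthonormal basis of the $K'$-biinvariant operators. For generic $\la$, we may take the image of $\cB$ by the unitary map $j(\tau_\la)^{1/2}\,\mathrm{Id}\otimes A(\bar P,P,\check\tau_{-\la})^{-1}$. The sum is then
$$j(\tau_\la)\sum_{\psi\in\cB}E^0(\la,\Pi_\la(f)\psi)(x)\,\overline{E^0(\la,\psi)(y)}.$$
It remains to integrate against $u(x,T)u(y,T)$.
\end{proof}

\begin{prop}\label{nontemp}
If $(G,H)$ is not tempered, there is $f$ such that, for each $\de>0$, we have $K^T(f)\geq c\,e^{c\|T\|}$ on $\cX_\de$ for some $c>0$.
\end{prop}

\begin{proof}
Let $f_1=f_2$ be the characteristic function of a compact open subgroup $K''\supset K_H$. Then $K_f\geq0$, and $K_f(x,y)=\vol(K'')^2/\vol(K''xK'')$ if $y\in K''xK''$. For $Z\in X_*(A_0)$, the volumes of $K_Ha_ZK_H$ and $K''a_ZK''$ are comparable to $q^{\rho_\fh(Z)}$ and $q^{\rho_\fg(Z)}$. If $u(a_Z,T)=1$, integration over $x,y\in K_Ha_ZK_H$ gives $K^T(f)\geq c'q^{2\rho_\fh(Z)-\rho_\fg(Z)}$, with $c'>0$ fixed. We take for $Z$ a multiple, of size comparable to $\|T\|$, of a cocharacter at which (\ref{temp}) fails.
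\end{proof}

From now on, we assume that $(G,H)$ is tempered.

\section{Regularized periods of constant terms}

We fix $(M,\tau)$. For $\psi\in V$, let $\psi^\natural_\la$ be the mean of $\Pi_\la(k_1,k_2)\psi$ over $K_H\times K_H$. It is a polynomial function on $\cO_\C$ with values in a finite dimensional subspace of $V$. Let $R\in\cR$ be of type $I$ and let $X\in\cX$ be $I$-dominant. We set
$$\Phi_R(\la,\psi;X)=\sum_{Q\in\cQ_I\text{ critical}}\ \int_{\{l\in L_H;\ X_Q(l)=X\}}E^0_{R,Q}(\la,\psi^\natural_\la)(l)\,\kappa_Q(l)\,dl.$$
The domains of integration are finite unions of double cosets of $K_L$, and the integrands are constant on these double cosets. We often omit $\la$ and $\psi$. We also set
$$\Phi^\flat_R(X)=\sum_{R'\in\cR,\ R'\subset R}(-1)^{|I_R|-|I_{R'}|}\,\Phi_{R'}(X).$$
The intervals of $\cR$ are Boolean lattices, so that
\begin{equation}\label{mob}
\Phi_R(X)=\sum_{R'\subset R}\Phi^\flat_{R'}(X).
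\end{equation}
Translation by $Z\in\cL_I$ multiplies $\Phi_R$ and $\Phi^\flat_R$ by $\om_{R,\la}(Z)$. We fix a set $\Xi_I$ of representatives modulo $\cL_I$ of the $I$-dominant points of $\cX$, whose projection on $\fa_I$ is bounded.

\begin{lem}\label{decay}
For $\psi\in V$, there are $C,\eta>0$ such that $\Phi^\flat_R(\la,\psi;\xi)$ is holomorphic for $\|\re\la\|\leq\eta$ and satisfies there
$$|\Phi^\flat_R(\la,\psi;\xi)|\leq Ce^{-\eta\|\xi\|},\qquad\xi\in\Xi_I.$$
\end{lem}

\begin{proof}
Let $\al\in I$ and $I'=I\setminus\{\al\}$. Let $t_\al$ be the operator of translation by $e^\De_\al$. We call a function of $(\la,X)$ $\al$-small if it is annihilated by a finite product $\prod_i(t_\al-c_ie^{\langle\la,Y_i\rangle})$, with $Y_i\in\Gamma$ and $0\leq|c_i|<1$. A sum of $\al$-small functions is $\al$-small. We first prove that
\begin{equation}\label{small}
\Phi_R-\sum_{R'\subset R,\ I_{R'}=I'}\Phi_{R'}\quad\text{is $\al$-small.}
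\end{equation}
By analytic continuation, we may take $\la$ generic in $\cO$. As $c_i=0$ is allowed, we may assume that $\al(X)$ is larger than a constant independent of $\la$.

Let $Q=wQ_Iw^{-1}\in\cQ_I$ be critical. The double cosets $K_LmK_L$ on which $X_Q=X$ are indexed by the points $h(m)\in wW_IX$ which are dominant for $P_0\cap L$. Since $\al(X)>0$, the set $wW_IX$ is the disjoint union of the sets $w'W_{I'}X$, for $w'\in wW_I/W_{I'}$. Let $Q'=w'Q_{I'}w'^{-1}=L'U'$. On $w'W_{I'}X$, the roots of $U'\cap L$ are at least equal to $\al(X)$. Hence a point of this set is dominant for $P_0\cap L$ if and only if $Q'\supset P_0$ and the point is dominant for $P_0\cap L'$.

Let $E'$ be the ordinary constant term of $E^0_{R,Q}(\la,\psi^\natural_\la)$ along $Q'\cap L$. Casselman's theorem for algebraic families (\cite{W}, I.4) applies by Lemma \ref{ct}. It shows that, for $\al(X)$ large independently of $\la$, we have at such a point
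$$E^0_{R,Q}(\la,\psi^\natural_\la)(m)=\de_{Q'\cap L}(m)^{1/2}E'(m).$$
By (\ref{mac}), the contribution of $Q$ to $\Phi_R(X)$ is thus
$$\sum_{Q'\in\cQ_{I'},\ Q'\subset Q}\ \int_{\{l\in L'_H;\ X_{Q'}(l)=X\}}E'(l)\,\kappa_{Q'}(l)\,dl .$$

In the term of index $Q'$, the operator $t_\al$ translates the integrand by the central element $a=a_{w'e^\De_\al}$ of $L'$. By the geometric lemma, $a$ acts on the Jacquet module from which $E'$ comes with eigenvalues in a fixed finite list $c_ie^{\langle\la,Y_i\rangle}$, and with Jordan blocks of bounded size. The induced representation is tempered and $a$ contracts $U'\cap L$ strictly. Hence $|c_i|\leq1$, and the part of $E'$ for which $|c_i|=1$ is the weak constant term. Moreover $\kappa_{Q'}(a)\leq1$ by (\ref{temp}). As $Q$ is critical, equality holds if and only if $Q'$ is critical. So the eigenvalues of modulus $1$ come exactly from the weak constant terms along the critical $Q'$. Each critical $Q'\in\cQ_{I'}$ lies in a unique $Q\in\cQ_I$, and this $Q$ is critical. Now (\ref{small}) follows from Lemma \ref{ct} {\it 2}.

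Each $R''\subset R$ with $\al\notin I_{R''}$ lies in a unique $R'\subset R$ of type $I_{R''}\cup\{\al\}$. Therefore $\Phi^\flat_R$ is a signed sum of the functions (\ref{small}) attached to these $R'$. It is thus $\al$-small for every $\al\in I$.

Let $X_0\in\cX$ be $I$-dominant. We have shown that the function
$$n\in\N^I\mapsto\Phi^\flat_R\Big(X_0+\sum_{\al\in I}n_\al e^\De_\al\Big)$$
satisfies a monic linear recurrence in each variable. For $\re\la$ small, the roots of these recurrences lie in a fixed disc of radius less than $1$, and the finitely many initial values are bounded. Hence this function decays exponentially in $n$, uniformly in $\la$. Finally, each $\xi\in\Xi_I$ can be written $X_0+\sum n_\al e^\De_\al+Z$, with $X_0$ in a finite set, $Z\in\cL_I$, and $\|Z\|+\|\xi\|=O(1+\|n\|)$. As $|\om_{R,\la}(Z)|\leq e^{\eta\|Z\|}$, the Lemma follows for $\eta$ small enough.
\end{proof}

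A \emph{face} is a pair $\ff=(R,S)$ of elements of $\cR$ with $R\subset S$. Its \emph{vertices} are the $S_0\in\cR$ such that $R\subset S_0\subset S$. Let $I\subset J$ be the types of $R$ and $S$. We set
$$\cL_\ff=\cL_I\cap\fa_J^\perp,\qquad\cO_\ff=\{\la\in\cO_\C;\ \om_{R,\la}\text{ is trivial on }\cL_\ff\}.$$
If $J_0$ is the type of a vertex, the $e^{J_0}_\al$, $\al\in J\setminus I$, form a basis of $\cL_\ff\otimes\R$. Let $\nu=\sum_{\al\in I}\al-\sum_{\al\notin J}\varpi_\al$. For $T\in\cX$ and generic $\la\in\cO_\ff\cap\cO$, the \emph{period of the face} $\ff$ is the Abel sum
\begin{equation}\label{face}
P^T_\ff(\la,\psi)=\lim_{s\to0^+}\ \sum_{X\in(D_{I,J}(T)\cap\cX)/\cL_\ff}\Phi_R(\la,\psi;X)\,e^{-s\nu(X)}.
\end{equation}

To see that it exists, we need a notation for geometric series. Let $\cL$ be a lattice, let $(e_j)_{j\in E}$ be a basis of $\cL\otimes\R$ contained in $\cL$, and let $C=p+\sum_j\R_{\geq0}\,e_j$, with $p$ rational. For $B\subset E$, let $\cL[B]$ be the intersection of $\cL$ with the span of the $e_j$, $j\in B$. If $\chi:\cL\to\C^*$ is a character which is trivial on $\cL[B]$, we set
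\begin{equation}\label{SB}
\cS_B(C,\chi)=\prod_{j\notin B}(1-\chi(e_j))^{-1}\sum_Z\chi(Z).
\end{equation}
Here $Z$ runs over the finitely many classes of $\cL/\cL[B]$ for which the coordinates of $Z-p$ of index $j\notin B$ lie in $[0,1)$.

For $I_1\subset J_0$ and $\xi\in\Xi_{I_1}$, the set
$$C_{I_1,J_0}(\xi,T)=\fa_{I_1}\cap\big(D_{J_0,J_0}(T)-\xi\big)$$
is such a cone for the lattice $\cL_{I_1}$. Its edges are the $e^{J_0}_\al$, $\al\notin I_1$, and its apex is $T_{J_0}+O(\|\xi\|)$.

\begin{lem}\label{series}
The limit (\ref{face}) exists for generic $\la\in\cO_\ff\cap\cO$, and it extends meromorphically to a neighborhood of $\cO_\ff\cap\cO$ in $\cO_\ff$. If $J_0$ is the type of any vertex of $\ff$, then
$$P^T_\ff(\la,\psi)=\sum_{R_1\subset R}\ \sum_{\xi\in\Xi_{I_1}}\Phi^\flat_{R_1}(\la,\psi;\xi)\ \cS_{J\setminus I}\big(C_{I_1,J_0}(\xi,T),\om_{R_1,\la}\big),\qquad\text{where } I_1=I_{R_1}.$$
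\end{lem}

\begin{proof}
We insert (\ref{mob}) in (\ref{face}), and we write $X=\xi+Z$ with $Z\in\cL_{I_1}$ in the term of index $R_1$. The form $\nu$ vanishes on $e^{J_0}_\al$ if $\al\in J\setminus I$, and it is positive on the other $e^{J_0}_\al$. So the sum over $Z$ is a convergent geometric series, equal to (\ref{SB}) for the character $\om_{R_1,\la}e^{-s\nu}$. By Lemma \ref{decay}, the sum over $\xi$ of the numerators converges uniformly for $s$ and $\re\la$ near $0$. The denominators do not depend on $\xi$. If $e$ is an edge which occurs in a denominator, then $\iota_{R_1}e$ is not in the span of $\iota_{R_1}\cL_\ff$. Hence $\om_{R_1,\la}(e)$ is nonconstant on each component of $\cO_\ff$, and we can let $s$ tend to $0$.
\end{proof}

The map $l\mapsto X_Q(l)_I$ is a homomorphism from $L_H$ to $\fa_I$. The same argument shows that its fibers carry regularized periods
$$P_R(\la,\psi;Z)=\sum_{Q\in\cQ_I\text{ critical}}\ \int^*_{\{l\in L_H;\ X_Q(l)_I=Z\}}E^0_{R,Q}(\la,\psi^\natural_\la)(l)\,\kappa_Q(l)\,dl.$$
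Here $\int^*$ is the limit at $s=0^+$ of the integral against $\exp(-s\sum_{\al\in I}\al(X_Q(l)))$. For $R=G$ and $H=PGL(2)$, this is the regularization of \cite{F} and \cite{DH}. Summing (\ref{face}) first in the directions $e^J_\al$, $\al\notin J$, we obtain
\begin{equation}\label{factor}
P^T_\ff(\la,\psi)=\prod_{\al\notin J}\big(1-\om_{R,\la}(e^J_\al)\big)^{-1}\sum_ZP_R(\la,\psi;Z).
\end{equation}
The sum is over the finitely many $Z$ in the projection of $\cX$ on $\fa_I$, modulo $\cL_\ff$, such that $Z_J\in T_J+\sum_{\al\notin J}[0,1)\,e^J_\al$.

Let $\cX'$ be the sublattice of finite index of those $T'\in\cX$ whose projections on all the spaces $\fa_{J_0}$ lie in $X_*(A_0)$. Let $S_0$ be a vertex of $\ff$, of type $J_0$. Then $D_{I,J}(T+T')=D_{I,J}(T)+T'_{J_0}$. Hence
\begin{equation}\label{transl}
P^{T+T'}_\ff(\la,\psi)=\om_{S_0,\la}(T'_{J_0})\,P^T_\ff(\la,\psi),\qquad T'\in\cX'.
\end{equation}

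\begin{prop}
The period $P(\la,\psi)=\int_H^*E^0(\la,\psi)(x)\,dx$ of the face $(G,G)$ is invariant under $\Pi_\la(H\times H)$.
\end{prop}

\begin{proof}
Let $\phi$ be a smooth function on $\cO$ whose support avoids the zeros of the denominators of Lemma \ref{series}, and the singularities of the intertwining operators and of their inverses. Let $\psi_\la$ be a polynomial family in $V$. The wave packet $\varphi=\int_\cO\phi(\la)E^0(\la,\psi_\la)\,d\la$ is a Harish-Chandra Schwartz function on $G$ (\cite{W}, Proposition VI.3.1). On $K_HmK_H$, it is therefore $O(q^{-\rho_\fg(h(m))/2}(1+\|h(m)\|)^{-N})$ for all $N$. By (\ref{temp}), it is integrable on $H$. The Abel limit is uniform on the support of $\phi$, so that
$$\int_H\varphi(x)\,dx=\int_\cO\phi(\la)P(\la,\psi_\la)\,d\la.$$
For $x,y\in H$, the left hand side takes the same value for $\psi_\la=\psi$ and for $\psi_\la=\Pi_\la(x,y)\psi$. As $\phi$ is arbitrary, the Proposition follows.
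\end{proof}

\section{Two preliminary lemmas}

We recall some facts on lattice points (\cite{BaP}, \S3). Let $\cL$ be a lattice, and let $\theta$ be a linear combination of characteristic functions of rational polyhedra in $\cL\otimes\R$. The formal series $\sum_{Z\in\cL}\theta(Z)\chi(Z)$ becomes a Laurent polynomial in $\chi\in\mathrm{Hom}(\cL,\C^*)$ after multiplication by suitable factors $1-\chi(k)$, with $k\neq0$. Division by these factors gives a rational function $\cS(\theta,\chi)$, which is linear in $\theta$. It equals the sum of the series on any open set of absolute convergence. It vanishes if $\theta$ is invariant under translation by a nonzero element of $\cL$. We identify a polyhedron with its characteristic function. Brion's theorem asserts that, for any rational polyhedron $\Om$, the function $\cS(\Om,\chi)$ is the sum of the functions attached to the tangent cones of $\Om$ at its vertices.

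We say that $\ep\in\fa_M$ is \emph{general} for a finite family of vectors of $\fa_M$ if, for each linearly independent subfamily, the orthogonal projection of $\ep$ on its span has all its coordinates nonzero. A subfamily is \emph{admissible} if it is linearly independent and these coordinates are all positive. The empty family is admissible.

Let $\cL$, $(e_j)_{j\in E}$ and $C$ be as in (\ref{SB}), and let $d:\cL\to\Gamma$ be a homomorphism. We set $v_j=de_j$ and $\chi_\la(Z)=\chi(Z)e^{\langle\la,dZ\rangle}$. Let $\ep$ be general for the $v_j$. For $B\subset E$, let $V_B$ be the span of the $v_j$, $j\in B$, and let $\ep_B$ be the component of $\ep$ orthogonal to $V_B$. If $B$, that is $(v_j)_{j\in B}$, is admissible, we set
$$\cO_B(\chi)=\{\la\in\cO_\C;\ \chi_\la\text{ is trivial on }\cL[B],\ \re\la\in\ep+V_B\}.$$
As $d$ is injective on $\cL[B]$, this is a coset of the annihilator of $d\cL[B]$ in $\cO$. Locally in $\chi$, it varies by a translation which depends holomorphically on $\chi$.

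We take $\chi$ in a small connected neighborhood of the torus of unitary characters, which depends only on $\ep$, $d$ and the $e_j$. Then $\re\la$ is close to $\ep_B$ on $\cO_B(\chi)$. For $j\notin B$ and $\la\in\cO_B(\chi)$, there are two cases.
\begin{enumerate}
\item[(a)] If $v_j\notin V_B$, then $\langle\ep_B,v_j\rangle\neq0$ since $\ep$ is general, and $\log|\chi_\la(e_j)|$ has the sign of this number.
\item[(b)] If $v_j\in V_B$, there are an integer $n_j>0$ and an element $k_j\in n_je_j+\cL[B]$ such that $dk_j=0$. We then have $\chi_\la(e_j)^{n_j}=\chi(k_j)$.
\end{enumerate}
Thus the integrals in the next lemma are meromorphic in $\chi$, and they are regular where all the $\chi(k_j)$ differ from $1$. The lemma is a variant of Paradan's decomposition.

\begin{lem}\label{cone}
For $Y\in\Gamma$, we have
$$\cS\big(C\cap d^{-1}(Y),\chi\big)=\sum_{B\ \mathrm{admissible}}\ \int_{\cO_B(\chi)}\cS_B(C,\chi_\la)\,e^{-\langle\la,Y\rangle}\,d\la .$$
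\end{lem}

\begin{proof}
Let $t_j$ be the characteristic function of the set of $Z$ such that the $j$-th coordinate of $Z-p$ is nonnegative. For $B$ admissible and $j\notin B$, let $b_j=1$ if $\langle\ep_B,v_j\rangle>0$, and $b_j=0$ otherwise. We set $\theta_B=\prod_{j\notin B}(t_j-b_j)$.

We first show that the integral of index $B$ equals $\cS(\theta_B1_{d^{-1}(Y)},\chi)$. The $k_j$ are linearly independent, so the conditions $|\chi(k_j)|<1$ define a nonempty open set of characters $\chi$. It is enough to work on this set. According to (a) and (b), we expand each factor $(1-z)^{-1}$ of (\ref{SB}) as $\sum_{n\geq0}z^n$ if $b_j=0$, and as $-\sum_{n<0}z^n$ if $b_j=1$. This gives
$$\cS_B(C,\chi_\la)=\sum_{Z\in\cL/\cL[B]}\theta_B(Z)\chi_\la(Z),$$
with absolute and uniform convergence on $\cO_B(\chi)$. The integral of $\chi_\la(Z)e^{-\langle\la,Y\rangle}$ vanishes unless $dZ-Y\in d\cL[B]$. In that case, the class has a unique representative $Z$ such that $dZ=Y$, and the integral equals $\chi(Z)$. Our claim follows.

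Expanding the products $\theta_B$, we get
$$\sum_{B\ \mathrm{admissible}}\theta_B=\sum_{B'\subset E}n(B')\prod_{j\notin B'}t_j,\qquad n(B')=\sum_B(-1)^{|B'\setminus B|}.$$
The last sum is over the admissible $B\subset B'$ such that $\langle\ep_B,v_j\rangle>0$ for all $j\in B'\setminus B$. The term $B'=\emptyset$ is the characteristic function of $C$. If $(v_j)_{j\in B'}$ is linearly dependent, then $1_{d^{-1}(Y)}\prod_{j\notin B'}t_j$ is invariant under a nonzero element of $\cL[B']\cap\ker d$, and it contributes $0$. It remains to see that $n(B')=0$ if $(v_j)_{j\in B'}$ is nonempty and linearly independent.

This is a form of Langlands' combinatorial lemma. Let $(v_j^*)$ be the dual basis of $(v_j)$ in $V_{B'}$, and consider the continuous map
$$\phi:\R^{B'}\to V_{B'},\qquad\phi(x)=\sum_{x_j>0}x_jv_j+\sum_{x_j<0}|x_j|v_j^*.$$
On the orthant where the positive coordinates are those of $B$, it is linear. Its determinant in the basis $(v_j)$ is $(-1)^{|B'\setminus B|}$ times the Gram determinant of $(v_j^*)_{j\in B'\setminus B}$. In particular $\phi$ is proper. The projection of $\ep$ on $V_{B'}$ has a preimage in this orthant if and only if $B$ occurs in $n(B')$. As $\ep$ is general, there is no preimage on a coordinate hyperplane. Hence $n(B')$ is the degree of $\phi$. Let $y\neq0$ be the point of least norm in the convex hull of the $v_j$. Then $\langle y,v_j\rangle>0$ and $\langle y,v_j^*\rangle\geq0$ for all $j$. So the image of $\phi$ lies in a half space, and the degree is $0$.
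\end{proof}

Now let $R,R'\in\cR$ be of types $I,I'$. We take
\begin{equation}\label{Ld}
\cL=\cL_I\times\cL_{I'},\qquad d(Z,Z')=\iota_RZ-\iota_{R'}Z'.
\end{equation}
For $\xi\in\Xi_I$, $\xi'\in\Xi_{I'}$, $Y\in\Gamma$ and $T\in\cX_\de$, we set $r=1+\|\xi\|+\|\xi'\|+\|Y\|$ and
$$\Om=\{(Z,Z')\in\fa_I\times\fa_{I'};\ \xi+Z\in D(T),\ \xi'+Z'\in D(T),\ d(Z,Z')=Y\}.$$
We write $X=\xi+Z$ and $X'=\xi'+Z'$. If $S_0\in\cR$ is of type $J_0$ and contains $R$ and $R'$, we set
$$C_{S_0}=C_{I,J_0}(\xi,T)\times C_{I',J_0}(\xi',T).$$

\begin{lem}\label{vert}
\begin{enumerate}
\item Let $J_1$ be the type of the smallest element of $\cR$ which contains $R$ and $R'$. On $\Om$, we have $X-X'=O(r)$, and $\al(X)=O(r)$ for $\al\in J_1$.
\item There is $c_\de>0$ such that, if $r\leq c_\de\|T\|$, then
$$\cS(\Om,\chi)=\sum_{S_0\supset R,R'}\cS\big(C_{S_0}\cap d^{-1}(Y),\chi\big).$$
\end{enumerate}
\end{lem}

\begin{proof}
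Write $R=sQ_Is^{-1}$ and $R'=s'Q_{I'}s'^{-1}$, and let $t=s'^{-1}s$. An element of $\cR$ of type $J$ containing $R$ and $R'$ exists if and only if $J\supset I\cup I'$ and $t$ fixes $\fa_J$ pointwise. Hence
$$J_1=I\cup I'\cup\{\al;\ te^\De_\al\neq e^\De_\al\}.$$
On $\Om$, we have $tX-X'=O(r)$. As $X$ and $X'$ lie in the same closed chamber of $W^G$, we have $\|X-X'\|\leq\|tX-X'\|$. Thus $X-X'$ and $X-tX$ are $O(r)$. For $\al\in I$ we have $\al(X)=\al(\xi)$, and for $\al\in I'$ we have $\al(X')=\al(\xi')$. Moreover,
$$X-tX=\sum_{\al\in\De}\frac{\al(X)}{\al(e^\De_\al)}\,(e^\De_\al-te^\De_\al),$$
and all the terms lie in the pointed cone generated by the positive coroots of $G$. So each term is $O(r)$. This proves {\it 1}.

By Brion's theorem, {\it 2} will follow if we show that the set of vertices of $\Om$ is the disjoint union of the sets of vertices of the $C_{S_0}\cap d^{-1}(Y)$, with the same tangent cones.

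The point $(T_{J_0},T_{J_0})$ satisfies all the conditions which define $C_{S_0}\cap d^{-1}(Y)$ with equality, up to $O(r)$. A vertex of this polyhedron is the unique solution of a subsystem of these equalities, so it equals $(T_{J_0},T_{J_0})+O(r)$. If $c_\de$ is small, (\ref{slack}) shows that the other inequalities which define $\Om$ hold strictly at this point. It is therefore a vertex of $\Om$, with the same tangent cone. It determines $S_0$, since $J_0=\{\al;\ \al(X)<\al(T)/2\}$.

Conversely, take a vertex of $\Om$, and define $J_0$ by the last formula. By {\it 1}, $J_0$ contains $J_1$ if $c_\de$ is small. So it is the type of some $S_0\supset R,R'$. For $\al\notin J_0$, both $\al(X)$ and $\al(X')$ are positive. For $\al\in J_0$, both are less than $\al(T)$, so that $\varpi_\al(X-T)$ and $\varpi_\al(X'-T)$ are negative by (\ref{opp}). Hence the inequalities which do not occur in $C_{S_0}$ are strict, and our point is a vertex of $C_{S_0}\cap d^{-1}(Y)$.
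\end{proof}

\section{Spectral side for tempered symmetric pairs}

For each $(M,\tau)$, we fix a small $\ep\in\fa_M$ which is general for the vectors $\pm\iota_Re^J_\al$, where $R\in\cR$, $J\supset I_R$ and $\al\notin I_R$.

Consider a triple $\bt=(\ff,\ff',S_0)$ formed by two faces $\ff=(R,S)$, $\ff'=(R',S')$ and a common vertex $S_0$, of type $J_0$. We say that $\bt$ is \emph{admissible} if the family
\begin{equation}\label{family}
\big(\iota_Re^{J_0}_\al\big)_{\al\in I_S\setminus I_R}\ \cup\ \big(-\iota_{R'}e^{J_0}_\al\big)_{\al\in I_{S'}\setminus I_{R'}}
\end{equation}
is admissible. This means that it is a basis of its span $V_\bt$, and that the projection of $\ep$ on $V_\bt$ has positive coordinates. For $\La\in\fa_{M,\C}$ small relative to $\ep$, we then set
$$\cO_\bt(\La)=\{\la\in\cO_\C;\ \la+\La\in\cO_\ff,\ \la\in\cO_{\ff'},\ \re\la\in\ep+V_\bt\}.$$
This is a coset of a closed subgroup of $\cO$. It is the translate of $\cO_\bt(0)$ by a linear function of $\La$. On this set, we define the generalized matrix coefficient
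$$m^T_\bt(\la,\La,f)=\sum_{\psi\in\cB}P^T_\ff\big(\la+\La,\Pi_{\la+\La}(f)\psi\big)\,\overline{P^T_{\ff'}(-\bar\la,\psi)}.$$

\begin{theo}\label{SS}
Let $(G,H)$ be a tempered symmetric pair and let $f=f_1\otimes f_2$, with $f_1,f_2\in C_c^\infty(G)$. For $T\in\cX$, set
\begin{equation}\label{kT}
k^T(f)=\sum_{(M,\tau)}c(\tau)\,\lim_{\La\to0}\ \sum_{\bt\ \mathrm{admissible}}\ \int_{\cO_\bt(\La)}m^T_\bt(\la,\La,f)\,d\la,
\end{equation}
where $\La$ tends to $0$ along a line in general position.
\begin{enumerate}
\item The limits exist. The function $k^T(f)$ is a quasi-polynomial in $T$, and it depends neither on the vectors $\ep$ nor on the lines.
\item For each $\de>0$, there are $C,c>0$ such that
$$|K^T(f)-k^T(f)|\leq Ce^{-c\|T\|},\qquad T\in\cX_\de.$$
\item The degree of $k^T(f)$ is at most $|\De|$. If $X_*(A_0)$ has covolume $1$, its part of degree $|\De|$ is, for dominant $T$,
$$\vol(D(T))\sum_{(M,\tau)}c(\tau)\sum_\ff\int_{\cO_\ff\cap\cO}\ \sum_{\psi\in\cB}P_\ff(\la,\Pi_\la(f)\psi)\,\overline{P_\ff(\la,\psi)}\,d\la.$$
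Here $\ff$ runs over the faces $(R,G)$ with $I_R=\emptyset$, whose periods $P_\ff=P^T_\ff$ do not depend on $T$.
\end{enumerate}
\end{theo}

\begin{proof}
By Lemma \ref{kernel}, we may fix $(M,\tau)$. Let $k^T_\tau(\La)$ be the sum over $\bt$ in (\ref{kT}). We compare it with the function $K^T_\tau(\La)$ of (\ref{Ktau}), for $T\in\cX_\de$. We may assume that $\de$ is small, so that the cone which defines $\cX_\de$ has interior points.

\medskip\noindent{\it Reduction to polytopes.} We have $P^T(\la,\psi)=\sum_{X\in D(T)\cap\cX}\Phi_G(X)$. By (\ref{mob}), this gives
$$P^T(\la,\psi)=\sum_{R_1\in\cR}\ \sum_{\xi\in\Xi_{I_1}}\Phi^\flat_{R_1}(\la,\psi;\xi)\sum_{Z\in\cL_{I_1},\ \xi+Z\in D(T)}\om_{R_1,\la}(Z),$$
where $I_1$ is the type of $R_1$. Given $(R_1,\xi)$ and $(R_1',\xi')$, we form the Fourier expansion
\begin{equation}\label{four}
\sum_{\psi\in\cB}\Phi^\flat_{R_1}\big(\la+\La,\Pi_{\la+\La}(f)\psi;\xi\big)\,\overline{\Phi^\flat_{R'_1}(-\bar\la,\psi;\xi')}=\sum_{Y\in\Gamma}g_\La(\xi,\xi',Y)\,e^{-\langle\la,Y\rangle}.
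\end{equation}
We use the notation (\ref{Ld}), $r$, $\Om$ and $C_{S_0}$ for the pair $(R_1,R'_1)$. By Lemma \ref{decay}, the left hand side of (\ref{four}) is holomorphic in a fixed neighborhood of $\cO$, and it decays exponentially in $(\xi,\xi')$. Hence there is $\eta_1>0$ such that, uniformly for small $\La$,
\begin{equation}\label{gdecay}
g_\La(\xi,\xi',Y)=O(e^{-\eta_1r}).
\end{equation}
Let $\chi^\La(Z,Z')=\om_{R_1,\La}(Z)\,\om_{R'_1,0}(Z')^{-1}$, so that $\chi^\La_\la(Z,Z')=\om_{R_1,\la+\La}(Z)\,\overline{\om_{R'_1,-\bar\la}(Z')}$. Integration over $\cO$ gives
\begin{equation}\label{Kpoly}
K^T_\tau(\La)=\sum_{R_1,R'_1}\ \sum_{\xi,\xi',Y}g_\La(\xi,\xi',Y)\,\cS(\Om,\chi^\La).
\end{equation}

We set
$$\cS'(\xi,\xi',Y,\La)=\sum_{S_0\supset R_1,R'_1}\ \sum_{B\ \mathrm{admissible}}\ \int_{\cO_B(\chi^\La)}\cS_B(C_{S_0},\chi^\La_\la)\,e^{-\langle\la,Y\rangle}\,d\la.$$
If $k=(Z,Z')$ is a nonzero element of $\ker d$, then $\iota_{R_1}Z\neq0$ and $\chi^\La(k)=\chi^0(k)e^{\langle\La,\iota_{R_1}Z\rangle}$. We choose $\La_0$ which is orthogonal to none of the vectors $\iota_{R_1}Z$ coming from the finitely many $k_j$ of case (b). This is what general position means. We take $\La=z\La_0$. By (a) and (b), there is $z_0>0$, independent of $\xi,\xi',Y$ and $T$, such that no denominator vanishes on the contours for $0<|z|\leq z_0$. The poles at $z=0$ have bounded order. By Lemmas \ref{vert} and \ref{cone}, we have for these $z$
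\begin{equation}\label{equal}
\cS(\Om,\chi^\La)=\cS'(\xi,\xi',Y,\La)\qquad\text{if }r\leq c_\de\|T\|.
\end{equation}

\medskip\noindent{\it The remaining terms.} If we replace $\ep$ by a smaller positive multiple, the admissible families do not change. By (a), (b) and Cauchy's theorem, neither do our integrals for $z$ near $0$. So we may take $\ep$ as small as we wish, and then $z_0$ such that $z_0\|\La_0\|\leq\|\ep\|$.

Let $|z|=z_0$. The denominators are then bounded away from $0$. The numerator of $\cS_B$ has a bounded number of terms, which can be represented by points at a bounded distance from the apex of $C_{S_0}$. This apex is $O(r+\|T\|)$, and so are all the points of $\Om$. Hence
\begin{equation}\label{crude}
|\cS(\Om,\chi^\La)|+|\cS'(\xi,\xi',Y,\La)|=O\big(e^{b\|\ep\|(r+\|T\|)}\big),
\end{equation}
where $b$ does not depend on $\ep$. The same bound holds for the integrands of $\cS'$. We choose $\ep$ such that $b\|\ep\|(1+c_\de^{-1})\leq\eta_1/2$. By (\ref{gdecay}) and (\ref{crude}), the terms with $r>c_\de\|T\|$ give an exponentially small contribution to (\ref{Kpoly}), and also to the same sum formed with $\cS'$. By (\ref{equal}), there is thus $c>0$ such that
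\begin{equation}\label{approx}
K^T_\tau(\La)=\sum_{R_1,R'_1}\ \sum_{\xi,\xi',Y}g_\La(\xi,\xi',Y)\,\cS'(\xi,\xi',Y,\La)+O(e^{-c\|T\|}),\qquad|z|=z_0.
\end{equation}

\medskip\noindent{\it Identification of the main term.} Our bounds allow us to sum under the integral signs. The sum over $Y$ gives back the left hand side of (\ref{four}).

Let $S_0\supset R_1$ be of type $J_0$. Every subset of $\De\setminus I_1$ can be written in a unique way as $J\setminus I$, with $I_1\subset I\subset J_0\subset J$. So the sets of edges of $C_{I_1,J_0}(\xi,T)$ correspond to the faces $\ff=(R,S)$ with vertex $S_0$ and $R\supset R_1$. Consequently, the pairs $(S_0,B)$ in $\cS'$ correspond to the triples $\bt=(\ff,\ff',S_0)$ with $R\supset R_1$ and $R'\supset R'_1$. The family $(v_j)_{j\in B}$ is (\ref{family}), and $\cO_B(\chi^\La)=\cO_\bt(\La)$. Neither depends on $R_1$ and $R'_1$. Moreover, $\cS_B(C_{S_0},\chi^\La_\la)$ is the product
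$$\cS_{I_S\setminus I_R}\big(C_{I_1,J_0}(\xi,T),\om_{R_1,\la+\La}\big)\ \overline{\cS_{I_{S'}\setminus I_{R'}}\big(C_{I'_1,J_0}(\xi',T),\om_{R'_1,-\bar\la}\big)}.$$
We fix $\bt$, and we sum over $R_1\subset R$, $R'_1\subset R'$, $\xi$ and $\xi'$. By Lemma \ref{series}, the integrand becomes $m^T_\bt(\la,\La,f)$. Thus the main term of (\ref{approx}) is $k^T_\tau(\La)$. The same computation shows that, for all $T\in\cX$, the function $k^T_\tau(z\La_0)$ is meromorphic for $|z|\leq z_0$, with no pole outside $0$.

\medskip\noindent{\it The limit.} By (\ref{transl}), we have
\begin{equation}\label{mtransl}
m^{T+T'}_\bt(\la,\La,f)=e^{\langle\La,\iota_{S_0}T'_{J_0}\rangle}\,m^T_\bt(\la,\La,f),\qquad T'\in\cX'.
\end{equation}
Hence each Laurent coefficient of $k^T_\tau(z\La_0)$ at $z=0$ is polynomial in $T$ on each coset of $\cX'$. The function $K^T_\tau(z\La_0)$ is holomorphic for $|z|\leq z_0$. We apply Cauchy's formula on the circle $|z|=z_0$ to (\ref{approx}). It shows that the coefficients of negative index are $O(e^{-c\|T\|})$ on $\cX_\de$, and that the constant coefficient is $K^T_\tau(0)+O(e^{-c\|T\|})$. A quasi-polynomial which tends to $0$ on $\cX_\de$ vanishes identically. So the limit exists for all $T\in\cX$, it satisfies {\it 2}, and it is determined by $K^T_\tau(0)$. This proves {\it 1} and {\it 2}.

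To prove {\it 3}, we use (\ref{Kpoly}) at $\La=0$. A point of $\Om$ is determined by $X$. If the set $J_1$ of Lemma \ref{vert} is nonempty, $\Om$ has therefore $O(r\|T\|^{|\De|-1})$ lattice points. Otherwise, $R_1=R'_1$ is of type $\emptyset$. Then $\Om$ has no lattice point unless $Y=\iota_{R_1}Z_0$ with $Z_0\in X_*(A_0)$, and in that case
$$\cS(\Om,\chi^0)=\om_{R_1,0}(Z_0)\vol(D(T))+O(r\|T\|^{|\De|-1}).$$
Let $\ff=(R_1,G)$. The sum $\sum_{Z_0}g_0(\xi,\xi',\iota_{R_1}Z_0)\,\om_{R_1,0}(Z_0)$ is the integral of (\ref{four}) over $\cO_\ff\cap\cO$, and $P_\ff=\sum_\xi\Phi^\flat_{R_1}(\xi)$. With (\ref{gdecay}) and {\it 2}, this gives {\it 3}.
\end{proof}

As in \cite{Ar} and \cite{DHSo}, the constant term $\tilde k(f)$ of $k^T(f)$ is the value at $0$ of the polynomial attached to the exponent $0$. It is the mean of the values at $0$ of the polynomials given by the cosets of $\cX'$. By (\ref{mtransl}), we have
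\begin{equation}\label{const}
\tilde k(f)=\frac1{[\cX:\cX']}\sum_{T\in\cX/\cX'}\ \sum_{(M,\tau)}c(\tau)\lim_{\La\to0}\ \sum_{\bt\ \mathrm{admissible}}e^{-\langle\La,\iota_{S_0}T_{J_0}\rangle}\int_{\cO_\bt(\La)}m^T_\bt(\la,\La,f)\,d\la.
\end{equation}

\noindent{\bf Remark.} Consider the pair of \cite{DH}, with $T=n\in\Z$. The discrete series of $G$ give the ordinary periods. Now let $\tau$ be a unitary character of $\E^\times$ which is trivial on $\F^\times$. Then $\cR=\{P,G,\bar P\}$. Set $z=e^\la$ and $\zeta=e^\La$. Let $p(z)$, $c_1(z)$ and $c_w(z)$ be the regularized period and the two integrated $C$-functions of \cite{DH}, evaluated at $\Pi_\la(f)\psi$. The periods of the faces $(G,G)$, $(P,P)$, $(\bar P,\bar P)$, $(P,G)$ and $(\bar P,G)$ are
$$p(z),\qquad\frac{z^nc_1(z)}{1-z^{-1}},\qquad\frac{z^{-n}c_w(z)}{1-z},\qquad c_1(1),\qquad c_w(1).$$
Let a tilde denote the complex conjugate of the value of the same linear form at $(\bar z^{-1},\psi)$. For $\ep<0$, there are seven admissible triples. Three of them give the integrals over $|z|=e^\ep$ of (\cite{DH}, Proposition 7.1). The other four give
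$$\frac{\zeta^n}{1-\zeta^{-1}}\,c_1(1)\tilde c_1(\zeta^{-1})+\frac{\zeta^{-n}}{1-\zeta}\,c_w(\zeta)\tilde c_w(1)+c_w(1)\tilde p(\zeta^{-1})+p(\zeta)\tilde c_1(1).$$
Up to the factor $2i\pi$ which comes from the measures, the limit at $\zeta=1$ is the sum of the remaining terms of that proposition. These are the derivatives at $z=1$, and the product $c_1(1)\tilde c_1(1)$ with the coefficient $2n+1$ or $2n+3$.

\section{A local relative trace formula for split groups}

Let $\underline H$ be any connected split reductive group over $\F$. Assume that $q$ is odd and that $\E/\F$ is unramified, and let $(G,H)$ be the corresponding Galois pair, with involution $\sigma$. The center is treated as in section \ref{not}.

We recall the geometric expansion of \cite{DHSo}. For a Levi subgroup $L\supset A_0$ of $H$, let $\mathcal T_L$ be a set of representatives of the classes of elliptic maximal tori of $L$. For $S\in\mathcal T_L$, let $S_\sigma$ be the torus of elements of $S(\E)$ which are inverted by $\sigma$. The Weyl integration formula of (\cite{DHSo}, \S1.3) provides finite sets $\varkappa_S\subset G$, positive constants $c_L$ and $c_{S,x}$, and a Jacobian $\De_\sigma$. For a $\sigma$-regular point $g$ of $\varkappa_SS_\sigma$, the weighted orbital integral is
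$$J^T(g,f)=|\De_\sigma(g)|_\F^{1/2}\iint f_1(x_1^{-1}gx_2)\,f_2(y_1^{-1}gy_2)\,v_L(x_1,y_1,x_2,y_2,T)\,d(x_1,x_2)\,d(y_1,y_2).$$
Both integrals are over $\mathrm{diag}(A_L)\backslash(H\times H)$. The weight $v_L$ is the explicit polynomial exponential function of (\cite{DHSo}, (2.12)), which is asymptotic to $\int_{A_H\backslash A_L}u(y_1^{-1}ax_1,T)u(y_2^{-1}ax_2,T)\,da$. We have exchanged the two functions of \cite{DHSo}, and we parametrize the truncation by our map $h$. We set
$$J^T(f)=\sum_Lc_L\sum_{S\in\mathcal T_L}\ \sum_{x\in\varkappa_S}c_{S,x}\int_{S_\sigma}J^T(x\gamma,f)\,d\gamma .$$
By (\cite{DHSo}, Theorem 2.3 and its corollary), $J^T(f)$ is a finite sum of polynomials in $T$ multiplied by unitary characters of $\cX$, and $K^T(f)-J^T(f)$ tends to $0$ as $T$ tends to infinity in $\cX_\de$. Let $\tilde J(f)$ be the constant term of $J^T(f)$.

\begin{theo}[Local relative trace formula]\label{LRTF}
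For all $f_1,f_2\in C_c^\infty(G)$, we have the following identity of polynomial exponential functions of $T$:
$$\sum_{L,S,x}c_L\,c_{S,x}\int_{S_\sigma}J^T(x\gamma,f)\,d\gamma=\sum_{(M,\tau)}c(\tau)\,\lim_{\La\to0}\ \sum_{\bt\ \mathrm{admissible}}\ \int_{\cO_\bt(\La)}m^T_\bt(\la,\La,f)\,d\la.$$
In particular, $\tilde J(f)$ is equal to the expression (\ref{const}).
\end{theo}

\begin{proof}
By Theorem \ref{SS}, the difference of the two sides is a finite sum of polynomials multiplied by unitary characters, and it tends to $0$ on every $\cX_\de$. Such a sum vanishes identically.
\end{proof}

For $\underline H=PGL(2)$, the terms of degree $1$ and $0$ correspond to the two parts of (\cite{DH}, Theorem 8.1).

We return to an arbitrary tempered symmetric pair. We say that $\gamma\in G$ is \emph{elliptic} if it has a neighborhood $\mathcal U$ such that, for each compact set $\mathcal C\subset G$, the set of $(x,y)\in H\times H$ for which $x^{-1}\mathcal Uy$ meets $\mathcal C$ is relatively compact. This is the usual compactness property of regular points with compact stabilizer.

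\begin{cor}\label{inv}
Let $\gamma$ be elliptic and let $f_1\in C_c^\infty(G)$. Let $\mathcal U$ be a small enough compact open neighborhood of $\gamma$, and let $f_2=\vol(\mathcal U)^{-1}1_{\mathcal U}$. Then, for any $T\in\cX$,
$$\int_{H\times H}f_1(x^{-1}\gamma y)\,dx\,dy=\sum_{(M,\tau)}c(\tau)\,\lim_{\La\to0}\ \sum_{\bt\ \mathrm{admissible}}\ \int_{\cO_\bt(\La)}m^T_\bt(\la,\La,f_1\otimes f_2)\,d\la.$$
\end{cor}

\begin{proof}
For $g$ near $\gamma$, the function $(x,y)\mapsto f_1(x^{-1}gy)$ is supported in a fixed compact set. Hence it does not depend on $g\in\mathcal U$ if $\mathcal U$ is small. Thus $K_f(x,y)=f_1(x^{-1}\gamma y)$ on $H\times H$, and $K^T(f)$ is equal to the orbital integral for large $T\in\cX_\de$. By Theorem \ref{SS}, the quasi-polynomial $k^T(f)$ is equal to this constant.
\end{proof}

\begin{thebibliography}{DHSo}
\bibitem[Ar]{Ar} J.~Arthur, \emph{A local trace formula}, Publ. Math. IH\'ES 73 (1991), 5--96.
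\bibitem[BaP]{BaP} A.~Barvinok, J.~Pommersheim, \emph{An algorithmic theory of lattice points in polyhedra}, in New perspectives in algebraic combinatorics, MSRI Publ. 38 (1999), 91--147.
\bibitem[BK]{BK} Y.~Benoist, T.~Kobayashi, \emph{Tempered reductive homogeneous spaces}, J. Eur. Math. Soc. 17 (2015), 3015--3036.
\bibitem[BP]{BP} R.~Beuzart-Plessis, \emph{On distinguished square-integrable representations for Galois pairs and a conjecture of Prasad}, Invent. Math. 214 (2018), 437--521.
\bibitem[DH]{DH} P.~Delorme, P.~Harinck, \emph{A local relative trace formula for $PGL(2)$}, arXiv:1608.08475.
\bibitem[DHSo]{DHSo} P.~Delorme, P.~Harinck, S.~Souaifi, \emph{Geometric side of a local relative trace formula}, Trans. Amer. Math. Soc. 371 (2019); numbering of arXiv:1506.09112.
\bibitem[F]{F} B.~Feigon, \emph{A relative trace formula for $PGL(2)$ in the local setting}, Pacific J. Math. 260 (2012), 395--432.
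\bibitem[FS]{FS} W.~Fulton, B.~Sturmfels, \emph{Intersection theory on toric varieties}, Topology 36 (1997), 335--353.
\bibitem[GO]{GO} M.~Gurevich, O.~Offen, \emph{A criterion for integrability of matrix coefficients with respect to a symmetric space}, J. Funct. Anal. 270 (2016); arXiv:1509.03041.
\bibitem[HW]{HW} A.~G.~Helminck, S.~P.~Wang, \emph{On rationality properties of involutions of reductive groups}, Adv. Math. 99 (1993), 26--96.
\bibitem[JLR]{JLR} H.~Jacquet, E.~Lapid, J.~Rogawski, \emph{Periods of automorphic forms}, J. Amer. Math. Soc. 12 (1999), 173--240.
\bibitem[Li]{Li} H.~Li, \emph{A local trace formula for $p$-adic infinitesimal symmetric spaces: the case of Guo--Jacquet}, arXiv:2105.00087.
\bibitem[M]{M} I.~G.~Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Publ. Ramanujan Institute 2, Madras, 1971.
\bibitem[Sp]{Sp} J.~Sparling, \emph{A local relative trace formula for $F^\times\backslash SL_2(F)$}, arXiv:0811.4462.
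\bibitem[SV]{SV} A.~Szenes, M.~Vergne, \emph{$[Q,R]=0$ and Kostant partition functions}, arXiv:1006.4149.
\bibitem[W]{W} J.-L.~Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003), 235--333.
\end{thebibliography}

\end{document}
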